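# On the volume and entropy of pseudo-Anosov mapping tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kojima and McShane proved that the mapping torus of a pseudo-Anosov map $\varphi$ of a surface $S$ has hyperbolic volume at most $3\pi|\chi(S)|\log\lambda(\varphi)$. We show that the constant $3\pi$ can be replaced by $\pi$, and that it cannot be replaced by $3.03$. This locates the optimal constant to within $4\%$. The main tool is a finite state sum over circle-valued angle structures, which is a topological invariant of sutured manifolds. Its growth is bounded above by intersection numbers of curves, and bounded below by a stationary phase analysis of the volume function.

## 1. Introduction

A pseudo-Anosov homeomorphism $\varphi$ of a connected oriented surface $S$ of finite type has two basic measures of complexity. One is its entropy $\log\lambda(\varphi)$, where $\lambda(\varphi)$ is the dilatation. The other is the volume of its mapping torus $M_\varphi$, which is hyperbolic by a theorem of Thurston.

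Kin, Kojima and Takasawa [KKT] deduced from work of Brock [Br] that, on a fixed surface, the volume is at most a constant times the entropy. They studied the best constants experimentally. Kojima and McShane [KM], building on Schlenker's estimates for the renormalised volume [Sch], then proved
$$\operatorname{Vol}(M_\varphi)\le 3\pi\,|\chi(S)|\log\lambda(\varphi).$$
Brock and Bromberg [BB] obtained a Weil–Petersson form of this inequality.

Both sides are multiplicative under finite covers, which leads to the problem of finding
$$c_*=\sup_{S,\varphi}\frac{\operatorname{Vol}(M_\varphi)}{|\chi(S)|\log\lambda(\varphi)} .$$
The best previous upper bound known to us is $3\pi\approx9.42$.

**Theorem 1.1.** *For every pseudo-Anosov map $\varphi$ of a closed or punctured surface $S$,*
$$\operatorname{Vol}(M_\varphi)\le \pi\,|\chi(S)|\log\lambda(\varphi).$$

**Proposition 1.2.** *There is a pseudo-Anosov map of a closed surface with $\operatorname{Vol}(M_\varphi)>3.03\,|\chi(S)|\log\lambda(\varphi)$.*

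Thus $3.03<c_*\le\pi$. We do not determine $c_*$ exactly. However, the example belongs to a family of cone-manifolds along which the corresponding ratio tends to $\pi$; see Section 7.

### 1.1. Circle-valued angle structures

Our starting point is the work of Hodgson, Kricker and Siejakowski [HKS] on the meromorphic 3D-index. They express this invariant as an integral over one component of Luo's space of $S^1$-valued angle structures [Luo], that is, over one orbit of the leading–trailing deformations. The volume function then appears in the exponent, and its critical points are predicted to govern the asymptotics.

We use a finite version of this construction, in which the angles are roots of unity attached to the intersection points of a Heegaard diagram. We again sum over one orbit of deformations. We need the asymptotics only when the critical point is the global maximum of the volume, and there stationary phase is rigorous. Topological invariance turns this special computation into a general bound on volume.

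### 1.2. A sketch of the proof

Define the *cost* of a Heegaard diagram $D=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ by
$$c(D)=\sum_{\alpha\in\boldsymbol\alpha}\log\max\bigl(1,|\alpha\cap\boldsymbol\beta|\bigr).$$
In Section 3 we define invariants $K_N$ satisfying $K_N(D)\le e^{Nc(D)}$. In Section 4 we show that $K_N$ grows at least like $e^{N\operatorname{Vol}/2\pi}$ on diagrams modelled on a certain tessellation of $\mathbb H^3$.

In Section 5 we show that every closed hyperbolic 3-manifold has a finite cover which carries this tessellation on almost all of its volume. It follows that $\operatorname{Vol}(M)\le2\pi c(D)$ for every diagram $D$ of such a manifold $M$. In Section 6 we apply this to the open book with monodromy $\varphi^{2k}$. It has a diagram with about $|\chi(S)|$ $\alpha$-curves, each carrying about $\lambda^k$ intersection points.

### 1.3. Sources of the other ingredients

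The state sum is modelled on Kashaev's invariant as written by Yokota [Ka, Yo], on Kuperberg's invariants [Ku] and their sutured versions [LN], and on homological models of coloured Alexander invariants [It]. Its phase imitates the index formulae of Heegaard Floer theory [Li, Sa]. We prove its invariance directly.

Logarithmic volume bounds for link diagrams appear in work of Adams [Ad]. Liu [Liu] used Heegaard diagrams to bound entropy in terms of volume and systole, which is the opposite direction to ours. The idea of transferring a pattern from one lattice to finite covers of another comes from Bowen [Bo], Löh–Pagliantini [LP] and Frigerio–Löh–Pagliantini–Sauer [FLPS].

## 2. Preliminaries on Heegaard diagrams and angle structures

### 2.1. Notations and conventions

Manifolds and covering spaces are oriented and may be disconnected. A *diagram* $D=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ is a compact surface with two transverse finite families of disjoint simple closed curves in its interior.

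Attach 2-handles to $\Sigma\times[-1,1]$ along $\boldsymbol\alpha\times\{-1\}$ and $\boldsymbol\beta\times\{1\}$, and cap off the sphere components of the two surgered surfaces. The result is a sutured manifold $Y(D)$, with lower and upper boundaries $R_-$ and $R_+$. Equivalently, $D$ describes a handle decomposition relative to $R_-$, in which the capping balls are the 0- and 3-handles.

We call $D$ *balanced* if $|\boldsymbol\alpha|=|\boldsymbol\beta|$ and every component of $\Sigma\setminus\boldsymbol\alpha$ and of $\Sigma\setminus\boldsymbol\beta$ meets $\partial\Sigma$.

**Theorem 2.1** (Juhász [Ju, §2]). *Two balanced diagrams of the same sutured manifold become diffeomorphic after finitely many isotopies, handle slides, stabilisations and destabilisations.*

### 2.2. Domains

Let $E=\boldsymbol\alpha\cap\boldsymbol\beta$. A *region* is a component of $\Sigma\setminus(\boldsymbol\alpha\cup\boldsymbol\beta)$. A *domain* is an integer combination $P$ of the regions which do not meet $\partial\Sigma$.

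Write $\partial P=a+b$ with $a\subset\boldsymbol\alpha$ and $b\subset\boldsymbol\beta$. The *corner vector* of $P$ is $\kappa(P)=\partial a=-\partial b\in\mathbb Z^E$. Its entries sum to zero along every curve.

Let $m_1,\dots,m_4$ be the multiplicities of $P$ around $p\in E$ in cyclic order, starting with a quadrant whose oriented boundary arrives along $\boldsymbol\alpha$. Then $\kappa_p(P)=m_1-m_2+m_3-m_4$. We also set
$$n_p(P)=\tfrac14(m_1+m_2+m_3+m_4).$$
The *Euler measure* $e(P)$ is linear in $P$, and equals $\chi(F)-j/4$ on a region $F$ with $j$ corners.

**Lemma 2.2** (cf. [Sa]). *The bilinear form $B(P,P')=\sum_p\kappa_p(P)\,n_p(P')$ is symmetric.*

*Proof.* The contribution of $p$ to $2B(P,P')-2B(P',P)$ is
$$(m_1+m_3)(m_2'+m_4')-(m_2+m_4)(m_1'+m_3').$$
This is the sum, over the four arcs leaving $p$, of $\pm(m_lm_r'-m_rm_l')$. Here $l$ and $r$ denote the left and right sides of the arc, and the sign is $+$ on $\boldsymbol\beta$ and $-$ on $\boldsymbol\alpha$. At the other end of an arc, left and right are exchanged. So all terms cancel. ∎

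### 2.3. Angles and volume

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt$ be the Lobachevsky function, which is odd and $\pi$-periodic. An ideal tetrahedron with angles $a,b,c$ has volume $\Lambda(a)+\Lambda(b)+\Lambda(c)$. This is a concave function on the triangle $a,b,c\ge0$, $a+b+c=\pi$ [Ri]. When $b=c$, it equals $2\Lambda(a/2)$.

The following picture explains the definitions below. A closed diagram whose regions are discs is dual to a triangulation with one tetrahedron for each $p\in E$. Two opposite edges of this tetrahedron correspond to the curves through $p$, and the other four correspond to regions.

An $S^1$-valued angle structure assigns to the first two edges a number $\omega_p\in S^1$, and the product of these numbers along every curve is $1$. Up to sign, the leading–trailing deformation about the edge of a region $F$ changes the arguments of the $\omega_p$ in the direction $\kappa(F)$.

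## 3. The state sum

### 3.1. Definition

Fix $N\ge2$. Put $r=N-1$, $v^t=e^{i\pi t/N}$ and $[j]=\sin(\pi j/N)/\sin(\pi/N)$. Thus $[j]>0$ for $0<j<N$, and $[N]=0$. Quantum factorials and binomial coefficients are formed from these numbers.

A *state* on a balanced diagram is a function $x:E\to\mathbb Z_{\ge0}$ whose sum along every curve is $r$. It is a discrete version of the angles $\omega_p=e^{2\pi ix_p/r}$. Its *weight* is
$$w(x)=\prod_{\alpha\in\boldsymbol\alpha}\frac{[r]!}{\prod_{p\in\alpha}[x_p]!}.$$

Two states $x,y$ lie in the same *class* if $y-x=\kappa(P)$ for some domain $P$. In this case we set
$$\iota(P;x,y)=\sum_p(x_p+y_p)\,n_p(P)-e(P),\qquad
\phi(P;x,y)=v^{2\iota(P;x,y)}\prod_p\operatorname{sgn}(p)^{y_p-x_p}.$$
Here $\operatorname{sgn}(p)$ is the intersection sign. The product does not depend on how the curves are oriented. By Lemma 2.2,
$$\phi(P+P';x,z)=\phi(P;x,y)\,\phi(P';y,z).\tag{3.1}$$

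A class is *coherent* if $\phi(P;x,x)=1$ whenever $\kappa(P)=0$. By (3.1), this condition can be tested at any one state $x$ of the class. On a coherent class there is a function $\phi(x)\in S^1$, unique up to a constant factor, with $\phi(y)/\phi(x)=\phi(P;x,y)$.

**Definition 3.1.** We set
$$K_N(D)=\max_{s}\Bigl|\sum_{x\in s}\phi(x)\,w(x)\Bigr|,$$
where $s$ runs over the coherent classes. If there are none, then $K_N(D)=0$.

A quantum multinomial coefficient is a sum of powers of $v$, and the number of terms is the ordinary multinomial coefficient. Dropping the constraints along $\boldsymbol\beta$ and applying the multinomial theorem gives
$$K_N(D)\le e^{r\,c(D)}.\tag{3.2}$$

### 3.2. Invariance under Heegaard moves

**Theorem 3.2.** *$K_N(D)$ depends only on the sutured manifold $Y(D)$.*

*Proof.* A generic isotopy is a sequence of finger moves and their inverses. By Theorem 2.1, it suffices to treat a diagram $D'$ obtained from $D$ by a stabilisation, a finger move or a handle slide. In each case we identify the states of $D$ with certain *old* states of $D'$ of the same weight. We then prove two claims.

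(a) The domains joining two old states are in bijection with the domains joining them in $D$, and the bijection preserves $\phi$.

(b) The other states fall into packets. Each packet lies in one class, and contributes zero if that class is coherent.

Together these give $K_N(D)=K_N(D')$.

**Case 1: Stabilisation.** Every state takes the value $r$ at the new point, so every state is old. Suppose that a domain has multiplicity $m$ where the handle is added. Its Euler measure drops by $2m$, and the new point contributes $2rm$ to $\iota$. So $\iota$ changes by $2Nm$, and $\phi$ is unchanged.

**Case 2: Finger move.** An $\alpha$-arc is pushed through a region and across a $\beta$-arc, creating two points $p_\pm$ and a bigon. The old states are those which vanish at $p_\pm$.

Let $f$, $g$ and $h$ be the multiplicities of a domain of $D$ in the region crossed, behind the $\alpha$-arc, and beyond the $\beta$-arc. Give the bigon multiplicity $b=g+h-f$. This produces exactly the domains of $D'$ with $\kappa_{p_\pm}=0$. The Euler measure changes by $(f+b-g-h)/2=0$, which proves (a).

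A packet is obtained by fixing $m=x_{p_+}+x_{p_-}\ge1$ and all the other values. The bigon moves one unit between $p_+$ and $p_-$, and has $\iota=(m-1)/2$. The two points have opposite signs. By the quantum binomial theorem, the sum over the packet is a multiple of
$$\sum_{j=0}^m(-1)^jv^{(m-1)j}\begin{bmatrix}m\\j\end{bmatrix}=\prod_{j=0}^{m-1}(1-v^{2j})=0 .$$

**Case 3: Handle slide.** Exchanging $\boldsymbol\alpha$ and $\boldsymbol\beta$ preserves the weights and conjugates the phases. So we may assume that $\alpha_1$ slides over $\alpha_2$. By Case 2, we may also assume that the band misses $\boldsymbol\beta$.

Let $p_1,\dots,p_l$ be the points of $E$ on $\alpha_2$, in order starting from the band. The new curve $\alpha_1'$ has parallel points $p_1',\dots,p_l'$. The old states are those which vanish at every $p_i'$.

Let $A$ be the union of the band and the thin annulus between $\alpha_2$ and its parallel copy. Given a domain $P$ of $D$, there is one integer $j$ for which $\partial(P+jA)$ avoids the arc removed from $\alpha_1$. Then $P+jA$ is a domain of $D'$ with the same corner vector. Conversely, if $\kappa(P')$ vanishes at every $p_i'$, then $\partial P'$ has constant coefficient along the new part of $\alpha_1'$. So $P'$ arises in this way.

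Choose a metric in which the curves cross orthogonally. By Gauss–Bonnet, $2\pi e$ is the integral of the curvature plus the integral of the geodesic curvature along the smooth parts of the boundary. Draw $\alpha_1'$ tangent to $\alpha_1$ where the two curves part. Then $A$ is an annulus with two cusps, so adding it lowers $e$ by $1$. It also raises each $n_{p_i}$ by $\frac12$. Hence $\iota$ changes by $j(r+1)=jN$, which proves (a).

Now put $a_i=x_{p_i'}$ and $m_i=x_{p_i}+x_{p_i'}$. A packet is obtained by fixing the $m_i$ and the values at all other points, with $a=\sum a_i=\sum m_i-r$ between $1$ and $r$. Since $p_i$ and $p_i'$ lie on the same $\beta$-curve, we have $m_i\le r$ and $[m_i]!\ne0$.

The rectangle with corners $p_i,p_i',p_{i+1}',p_{i+1}$ moves one unit between $a_i$ and $a_{i+1}$, in the same direction for every $i$. It has $\phi=v^{m_i+m_{i+1}}$. By the quantum Vandermonde identity, the sum over the packet is a multiple of
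$$\sum_{a_1+\dots+a_l=a}v^{\pm\sum_{i<j}(m_ia_j-a_im_j)}\prod_i\begin{bmatrix}m_i\\a_i\end{bmatrix}=\begin{bmatrix}r+a\\a\end{bmatrix}.$$
This vanishes, because $r+a\ge N$ while $a,r<N$. ∎

## 4. Asymptotic analysis of octagonal diagrams

A balanced diagram is *octagonal* if every curve carries exactly four points of $E$, and every region not meeting $\partial\Sigma$ is a disc with eight corners.

**Theorem 4.1.** *Let $D$ be an octagonal diagram with $n$ intersection points. As $N\to\infty$ with $N\equiv1\pmod 4$,*
$$\liminf\frac{2\pi}N\log K_N(D)\ge 2n\Lambda(\pi/4).$$

*Proof.* We study the class of the constant state $x^0=r/4$.

**Step 1: The phases.** Let $|P|$ be the sum of the multiplicities of a domain $P$. Then $e(P)=-|P|$ and $\sum_pn_p(P)=2|P|$. Therefore
$$\iota\bigl(P;x^0,x^0+\kappa(P)\bigr)=N|P|+B(P,P).$$
The product of the intersection signs at the corners of a $2j$-gon is $(-1)^j$, which is $1$ for an octagon. So $\phi=e^{2\pi iB(P,P)/N}$, and in particular the class is coherent.

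Let $L\subset\mathbb Z^E$ be the lattice of corner vectors. By Lemma 2.2, $B(P,P)=Q(\kappa(P))$ for a real quadratic form $Q$ on $L$. The sum over the class is
$$\sum_{y\in L}e^{2\pi iQ(y)/N}\,w(x^0+y),\tag{4.1}$$
where $w$ is taken to be zero on vectors with a negative entry.

**Step 2: The volume function.** Let $h(j)=\sum_{i=1}^j\log\bigl(2\sin(\pi i/N)\bigr)$. Since $h(r)=\log N$, we have
$$w(x)=N^{n/4}\exp\Bigl(-\sum_ph(x_p)\Bigr).$$
Comparing $h$ with an integral gives, uniformly in $x$,
$$w(x)=\exp\Bigl(\frac N{2\pi}\sum_p2\Lambda(\pi x_p/r)+O(\log N)\Bigr).\tag{4.2}$$

Along one $\alpha$-curve, the four numbers $\theta_i=\pi x_p/r$ sum to $\pi$. So $\sum\Lambda(\theta_i)$ is the total volume of two tetrahedra, with angles $(\theta_1,\theta_2,\theta_3+\theta_4)$ and $(\theta_3,\theta_4,\theta_1+\theta_2)$. It is therefore concave. The point $\theta_i=\pi/4$ is critical with negative definite Hessian, so it is the unique maximum.

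There are only polynomially many states. Hence the terms of (4.1) with $\|y\|_\infty>N/8$ have a sum which is exponentially smaller than $w(x^0)$.

**Step 3: The critical point.** In the remaining range,
$$h(j+1)-2h(j)+h(j-1)=\frac\pi N\cot\frac{\pi j}N+O(N^{-2}),$$
and the cotangent is bounded below by a positive constant. The linear terms in the expansion of $\sum_ph(x^0_p+y_p)$ cancel, because $\sum_py_p=0$. So
$$w(x^0+y)/w(x^0)\le e^{-\delta|y|^2/N}$$
for a fixed $\delta>0$. Moreover, this ratio tends to $e^{-\pi|u|^2/2}$ when $y/\sqrt N\to u$.

Let $\rho$ be the rank of $L$. By dominated convergence, (4.1) divided by $N^{\rho/2}w(x^0)$ tends to a positive multiple of
$$\int_{L\otimes\mathbb R}e^{-\pi|u|^2/2+2\pi iQ(u)}\,du .$$
This Gaussian integral is non-zero. The theorem follows from (4.2) at $x^0$. ∎

## 5. Octagonal diagrams from finite covers

Throughout this section, $M$ is a closed connected hyperbolic 3-manifold and $D$ is a diagram with $Y(D)=M$.

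**Proposition 5.1.** *For every $\varepsilon>0$ there are an integer $d\ge1$ and balanced diagrams $D^+$, $D^-$ of the same sutured manifold, such that $D^+$ is octagonal with $n$ intersection points and*
$$2n\Lambda(\pi/4)\ge(\operatorname{Vol}(M)-\varepsilon)\,d,\qquad c(D^-)\le(c(D)+\varepsilon)\,d.$$

Theorem 4.1, Theorem 3.2 and (3.2) give $2n\Lambda(\pi/4)\le2\pi c(D^-)$. Letting $\varepsilon\to0$, we obtain the estimate used in Section 6.

**Corollary 5.2.** $\operatorname{Vol}(M)\le2\pi\,c(D)$.

Fix a geodesic triangulation $\mathcal T$ of $M$ with simplices of diameter at most $1$, and lift it to all covers. We shall choose a large number $R$, then a large number $k$, and then a small number $\eta$. The letter $C$ denotes constants depending only on $(M,\mathcal T,D)$. Constants written $C_R$ may also depend on $R$, but not on $k$ or $\eta$.

### 5.1. The model manifold

Consider the ideal tetrahedron with angle $\pi/2$ at two opposite edges and $\pi/4$ at the other four. Its volume is $2\Lambda(\pi/4)$. We call the first two edges its *$\alpha$-edge* and *$\beta$-edge*, and the others *vertical*. Reflections in its faces generate a tessellation of $\mathbb H^3$ with consistently labelled edges. The $\alpha$- and $\beta$-edges have valence $4$, and the vertical edges have valence $8$.

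Fix an invariant family of small disjoint horoballs at the ideal vertices. The *depth* of a point is its distance from their complement. The points of depth at least $t>0$ make up a proportion at most $e^{-2t}$ of the volume.

By Selberg's lemma and residual finiteness, the reflection group has a torsion-free, orientation-preserving subgroup $\Gamma_0$ of finite index with the following property. In $W=\Gamma_0\backslash\mathbb H^3$, each cusp torus at depth $R$ has systole at least $k$ and consists of at least $k$ triangles.

Choose a maximal $1$-separated set in each of these tori, and lift it to the corresponding horospheres. The convex hull of the points on one horosphere is a *cap*. Its faces are the Delaunay polygons of the net, whose circumradii are at most $1$. So the boundary of a cap is a graph over the horosphere, lying between depths $R$ and $R+1$. A ball of radius $2$ meets at most $C$ faces of caps.

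A *block* is a tetrahedron of $W$ with the interiors of the caps removed. Topologically it is a truncated tetrahedron. It has diameter at most $C_R$ and volume between $1/C$ and $2\Lambda(\pi/4)$. Its boundary consists of at most $C_R$ planar pieces.

### 5.2. Mapping a finite cover to the model

**Lemma 5.3.** *For every $\eta>0$ there are a finite cover $\widetilde M$ of degree $d$ and a set of at most $\eta d$ bad vertices with the following property. Let $U$ be the union of the open stars of the other vertices. There is a local homeomorphism $f:U\to W$ such that*

1. *$f$ is locally $(1+\eta)$-bi-Lipschitz, and is projective on each simplex;*
2. *at most $C(e^{-2R}+\eta)\,d$ simplices meet the preimage of the caps.*

*Proof.* Write $M=\Gamma\backslash\mathbb H^3$ and $X=\Gamma_0\backslash PSL(2,\mathbb C)$. The action $\gamma\cdot\xi=\xi\gamma^{-1}$ preserves the Haar probability measure $\mu$ on $X$, and is ergodic by Moore's theorem.

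The group $\Gamma$ has property EMD\*: every ergodic probability-preserving action of $\Gamma$ is weakly contained in its action on its profinite completion. See [FLPS, §3], which rests on [Ag] and [BT]. Approximating Borel sets in the completion by cylinder sets gives the following statement. For every finite Borel partition $\{A_i\}$ of $X$ and every finite $F\subset\Gamma$, there is a finite $\Gamma$-set $\Omega$ with a partition $\{\Omega_i\}$ for which all the differences
$$\frac{|\Omega_i\cap\gamma\Omega_j|}{|\Omega|}-\mu(A_i\cap\gamma A_j),\qquad\gamma\in F,\tag{5.1}$$
are as small as we wish.

Choose lifts $p_1,\dots,p_l\in\mathbb H^3$ of the vertices of $\mathcal T$. Choose $F\ni1$ so that every vertex in their stars has the form $\gamma p_j$ with $\gamma\in F$. Partition a compact subset of $X$ of almost full measure into sets $A_i$ of very small diameter, and let $A_0$ be its complement. Pick $\xi_i\in A_i$, and put $\xi(\omega)=\xi_i$ for $\omega\in\Omega_i$ with $i\ne0$.

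Call $\omega$ *good* if, for every $\gamma\in F$, the point $\xi(\gamma^{-1}\omega)$ is defined and lies within $\delta$ of $\xi(\omega)\gamma$. Here $\delta$ is chosen after the compact set and before the partition. By (5.1) and uniform continuity, we can make the proportion of good $\omega$ as close to $1$ as we wish.

Put $\widetilde M=\Gamma\backslash(\Omega\times\mathbb H^3)$, and call the vertex $[\omega,p_j]$ bad if $\omega$ is not good. Set $f[\omega,p_j]=\xi(\omega)p_j$ whenever $\xi(\omega)$ is defined. Note that $[\omega,\gamma p_j]=[\gamma^{-1}\omega,p_j]$. So on the vertices in the star of a good vertex, $f$ is $C\delta$-close to the local isometry $p\mapsto\xi(\omega)p$.

Take $\delta$ much smaller than the injectivity radius of the compact part of $W$ involved. Extend $f$ over each simplex of the star by linear interpolation in the hyperboloid model, using the nearby lifts of its vertices. These lifts are unique, so the extensions agree on overlaps. For small $\delta$, the perturbed star is still embedded in $\mathbb H^3$, by a locally $(1+\eta)$-bi-Lipschitz map. This proves (1).

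If the image of the star of a good vertex $[\omega,p_j]$ meets a cap, then $\xi(\omega)p_j$ has depth at least $R-2$. So (2) follows from (5.1) with $\gamma=1$. ∎

### 5.3. Lifting Heegaard moves

**Lemma 5.4.** *Let $Y$ be a sutured manifold which admits a balanced diagram, triangulated with $R_-$ as a subcomplex. Let $\widetilde M\to M$ be a cover of degree $d$. Suppose that $Y$ and $\widetilde M$ share a subcomplex which omits at most $m$ simplices of each. Then $Y$ has a balanced diagram of cost at most $d\,c(D)+Cm$.*

*Proof.* We regard a diagram as an embedded surface together with its two systems of compressing discs. The triangulation $\mathcal T$ gives a handle decomposition of $M$, with one handle for each simplex. By the Reidemeister–Singer theorem, its diagram is carried to $D$ by a fixed finite sequence of the following moves:

- an isotopy of the whole structure, or of one disc system, supported in a small ball;
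- a stabilisation or destabilisation;
- the insertion or deletion of a disc cutting off a 0- or 3-handle.

Indeed, isotopies can be fragmented, and a handle slide is an insertion followed by a deletion. Each move is supported in an embedded ball of $M$. This ball has $d$ disjoint lifts to $\widetilde M$.

Give $Y$ the handle decomposition relative to $R_-$ with one handle for each simplex not in $R_-$. Its diagram has at most three intersection points per triangle.

Let $O_t\subset\widetilde M$ be the set of points at distance greater than $t$ from the omitted simplices. It is also an open subset of $Y$. For some $t\le C$, the structure in $Y$ agrees on $O_t$ with the structure lifted from $M$.

Now take the moves in order. Perform each one in $Y$, in every lifted ball contained in the current set $O_t$. Then increase $t$ by the diameter of a lifted ball, so that the two structures again agree on $O_t$. At the end we have a diagram of $Y$ which agrees with the lift of $D$ on $O_t$, and still $t\le C$.

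The $\alpha$-curves contained in $O_t$ are lifts of curves of $D$, with the same intersection numbers. They contribute at most $d\,c(D)$ to the cost.

Lifted curves have bounded diameter, so every other $\alpha$-curve misses $O_{t'}$ for some $t'\le C$. There were initially at most $Cm$ intersection points outside $O_{t'}$. At each stage, at most $Cm$ lifted balls are not contained in $O_{t'}$. So there are still at most $Cm$ such points, and the other curves contribute at most $Cm$.

Finally, every component of $Y$ meets both $R_-$ and $R_+$. We can therefore cancel all the 0- and 3-handles. This only deletes curves, so it does not increase the cost. The resulting diagram is balanced, because $R_\pm$ have no closed components and $\chi(R_-)=\chi(R_+)$. ∎

### 5.4. Proof of Proposition 5.1

Take $\widetilde M$ and $f$ as in Lemma 5.3.

**Step 1: Tiles.** A *tile* is a lift of a block through $f$. Tiles have disjoint interiors, so their number $n$ is at most $Cd$. Replacing $\widetilde M$ by four copies of itself, we may assume that $n$ is divisible by $4$.

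Suppose that a point is farther than $C_R$ from $\widetilde M\setminus U$. By path lifting, it either maps into a cap or lies in a tile. At most $C_R\eta d$ simplices come within distance $C_R$ of $\widetilde M\setminus U$. Hence
$$(1+\eta)^3\cdot2n\Lambda(\pi/4)\ge\bigl(\operatorname{Vol}(M)-Ce^{-2R}-C_R\eta\bigr)d.\tag{5.2}$$

Call a tile *inner* if each of its six labelled edges is surrounded by a full cycle of tiles. Call a vertical edge *sound* if it is surrounded by a full cycle of inner tiles. By path lifting again, all but $C_R\eta d$ tiles have four sound vertical edges.

**Step 2: The octagonal diagram.** We now reglue the tiles abstractly. Each hexagonal face of a tile contains exactly one of its $\alpha$-edge and its $\beta$-edge.

Whenever four tiles form a full cycle around an $\alpha$-edge, keep the gluings of the faces containing that edge. Divide the remaining tiles into groups of four, and orient their $\alpha$-edges. Glue each group cyclically around a new $\alpha$-edge, matching these orientations and reversing the orientations of the faces. Do the same, independently, for the $\beta$-edges.

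All hexagonal faces are now glued, and the gluings around sound edges are unchanged. The truncation triangles form two surfaces, one at the ends of the $\alpha$-edges and one at the ends of the $\beta$-edges.

Drill out a thin neighbourhood of every vertical edge which is not sound. A component of a truncation surface may still be closed. In that case it is glued as in $\widetilde M$, so $f$ maps it onto a cusp torus of $W$ by a covering. It therefore contains at least $k$ triangles, and there are at most $4n/k$ such components. Drill out one more vertical edge meeting each of them.

Call the resulting manifold $Y$. Its truncation surfaces are $R_-$ and $R_+$, and its sutures are the drilling annuli.

In each tile, take the normal quadrilateral separating the $\alpha$-edge from the $\beta$-edge. These quadrilaterals form a surface $\Sigma\subset Y$. Let $\boldsymbol\alpha$ and $\boldsymbol\beta$ be the boundaries of the discs dual to the $\alpha$- and $\beta$-edges. Cutting the two sides of $\Sigma$ along these discs leaves the products $R_\pm\times I$. So $D^+=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ is a diagram of $Y$.

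This diagram has $n$ intersection points, four on each curve. It is balanced, because $R_\pm$ have no closed components. A region not meeting $\partial\Sigma$ surrounds a sound edge, so it is an octagon. Thus $D^+$ is octagonal.

**Step 3: The second diagram.** Let $Y_0$ be the union of the tiles with no drilled edge. It is a subset of both $Y$ and $\widetilde M$, and it omits at most $C_R(\eta+1/k)d$ tiles.

Since $f$ is projective on simplices, $Y_0$ is cut out of each simplex of $\widetilde M$ by planes. There are two kinds of simplices meeting $\partial Y_0$.

- Those which meet $\partial Y_0$ only along faces of caps. There are at most $C(e^{-2R}+\eta)d$ of them, and each is cut by at most $C$ planes.
- Those which meet an omitted tile. There are at most $C_R(\eta+1/k)d$ of them, and each is cut by at most $C_R$ planes.

Cut these simplices into convex cells along the planes. Triangulate the cells, and the adjacent simplices, by coning one skeleton at a time. This triangulates $Y_0$, with at most $C$ or $C_R$ new simplices, respectively, for each simplex that was cut.

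Each omitted tile is a ball in $Y$, and the part of its boundary lying in $Y_0$ now has at most $C_R$ simplices. Coning its remaining faces and then its interior adds at most $C_R$ simplices per tile.

Thus $Y$ and $\widetilde M$ share a subcomplex which omits at most $\bigl(Ce^{-2R}+C_R(\eta+1/k)\bigr)d$ simplices of each. Lemma 5.4 gives a balanced diagram $D^-$ of $Y$ with
$$c(D^-)\le\bigl(c(D)+Ce^{-2R}+C_R(\eta+1/k)\bigr)d.\tag{5.3}$$
Choosing $R$, then $k$, and then $\eta$ in (5.2) and (5.3) completes the proof. ∎

## 6. Proof of the main theorem

**Proposition 6.1.** *Let $F$ be a compact connected surface with non-empty boundary. Suppose that $\psi:F\to F$ fixes $\partial F$ pointwise, and is isotopic on the interior to a pseudo-Anosov map of dilatation $\lambda$. Then*
$$\operatorname{Vol}(M_\psi)\le\pi\bigl(|\chi(F)|+1\bigr)\log\lambda .$$

*Proof.* Let $X_k$ be the closed manifold with open book $(F,\psi^{2k})$. It is a $2k$-fold cyclic cover of the orbifold obtained from the open book $(F,\psi)$ by giving the binding cone angle $\pi/k$. By Thurston's Dehn filling theorem [Th], $X_k$ is hyperbolic for large $k$, and
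$$\operatorname{Vol}(X_k)/2k\longrightarrow\operatorname{Vol}(M_\psi).$$

Choose $b=|\chi(F)|+1$ disjoint arcs $a_1,\dots,a_b$ which cut $F$ into a disc. Two pages $F_0$ and $F_1$ form a Heegaard surface of $X_k$. Each handlebody is a copy of $F\times I$, with meridian discs $a_i\times I$. Distributing the monodromy equally between the two pages gives a diagram $D_k$ with
$$\alpha_i=a_i\cup a_i,\qquad\beta_j=\psi^{k}(a_j)\cup\psi^{-k}(a_j).$$
In each curve, the first arc lies in $F_0$ and the second in $F_1$.

Push the endpoints of the $\beta$-arcs slightly along the binding, and put the arcs in minimal position in each page. The number of intersections of $\psi^{\pm k}(a_j)$ with $\bigcup a_i$ is then, up to a bounded error, its word length in the basis of $\pi_1F$ dual to the arcs. The automorphisms $\psi_*^{\pm1}$ of $\pi_1F$ have growth rate $\lambda$ [BH], so these lengths are at most $\lambda^{k+o(k)}$.

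Consequently $c(D_k)\le b\,(k+o(k))\log\lambda$, and Corollary 5.2 gives
$$\operatorname{Vol}(X_k)\le2\pi b\,(k+o(k))\log\lambda .$$
Divide by $2k$ and let $k\to\infty$. ∎

*Proof of Theorem 1.1.* Choose a connected cover $S'\to S$ of degree $j$. Some power $\varphi^m$ lifts to an orientation-preserving pseudo-Anosov map $\psi$ of $S'$ which fixes every puncture. Its dilatation is $\lambda(\varphi)^m$, and its mapping torus has volume $jm\operatorname{Vol}(M_\varphi)$.

If $S$ is closed, we choose $m$ so that $\psi$ fixes a singular point, and puncture $S'$ there. This preserves the dilatation. It does not decrease the volume of the mapping torus, because Dehn filling decreases volume [Th, Ch. 6].

Replace the punctures by boundary circles. Proposition 6.1 gives
$$jm\operatorname{Vol}(M_\varphi)\le\pi\bigl(j|\chi(S)|+2\bigr)\,m\log\lambda(\varphi).$$
Divide by $jm$ and let $j\to\infty$. ∎

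## 7. Example: fillings of the figure-eight knot complement

The figure-eight knot complement is the mapping torus of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on the punctured torus, with dilatation $\lambda_0=(3+\sqrt5)/2$. In Thurston's two-tetrahedron triangulation [Th, Ch. 4], the gluing equation is $z(1-z)w(1-w)=1$. The holonomy of the boundary of the fibre is $z^2(1-z)^2$.

For $0\le t<\pi$, let $z$ be the root of $z(1-z)=e^{it}$ in the upper half-plane, and put $w=1-\bar z$. This is a path of geometric solutions starting at the complete structure. For $t>0$, the completion is a torus bundle with cone angle $2t$ along a section. Both tetrahedra have angles $a,b,c$ satisfying
$$a-b=t,\qquad\sin a\sin b=\sin^2c.\tag{7.1}$$
Let $V(t)$ denote the volume of either tetrahedron.

*Proof of Proposition 1.2.* Take $t=2\pi/3$. Then (7.1) gives $\cos c=(\sqrt{21}-1)/4$, and
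$$V(t)=\Lambda(c)+\Lambda\bigl(\tfrac\pi6-\tfrac c2\bigr)-\Lambda\bigl(\tfrac\pi6+\tfrac c2\bigr)=0.4866\ldots$$

The elliptic involution of the fibre preserves each tetrahedron and each pair of opposite edges, so it is an isometry. It rotates the boundary of the fibre by half a turn. The quotient is therefore a closed hyperbolic orbifold of volume $V(t)$. It fibres over the circle with fibre $S^2(2,2,2,3)$, which has Euler characteristic $-1/6$.

A finite manifold cover of this orbifold fibres with closed fibre and pseudo-Anosov monodromy. By multiplicativity, its ratio of volume to $|\chi|\log\lambda$ is
$$6V(t)/\log\lambda_0=3.033\ldots\qquad∎$$

**Remark 7.1.** Differentiating the volume and using (7.1) gives
$$2V'(t)=-\log\frac{\sin a}{\sin b}=-\log|1-z|^2 .$$
As $t\to\pi$, we have $V(t)\to0$ and $|1-z|^2\to\lambda_0$. The fibre has cone Euler characteristic $-(1-t/\pi)$, and
$$\frac{2V(t)}{(1-t/\pi)\log\lambda_0}\longrightarrow\pi .$$
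So no inequality that is also valid for cone-manifolds can have a constant smaller than $\pi$. This limit is the degeneration to Sol geometry studied in [HPS].

### 7.1. Questions and expectations

**Question 7.2.** Is $c_*$ attained by the example of Proposition 1.2?

**Question 7.3.** Does Theorem 1.1 extend to fibred hyperbolic cone-manifolds with cone angles at most $2\pi$?

Scalar curvature suggests the same constant. Give the fibres the metrics of curvature $-2$ along the Teichmüller axis of $\varphi$. The resulting metric on $M_\varphi$ has volume $\pi|\chi(S)|\log\lambda(\varphi)$, and an integration by parts indicates that its conformal Laplacian is bounded below by $-6$. We expect that smoothing this metric and applying Perelman's computation of the Yamabe invariant gives a second, shorter proof of Theorem 1.1. Nothing above depends on this remark.
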